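\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sfr}{\mathfrak{s}}

\begin{document}

\title[Slopes of chirally cosmetic surgeries]{Only the $(2,k)$ torus knots admit chirally cosmetic surgeries along slopes of the same sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-trivial knot with chirally cosmetic surgeries along slopes of the same sign is a $(2,k)$ torus knot. Together with an analysis of slopes of opposite signs, this shows that on every other non-trivial knot, chirally cosmetic surgeries have slopes $r$ and $-r$. In particular, the chirally cosmetic surgery conjecture holds for all L-space knots and all positive knots.
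\end{abstract}

\maketitle

\section{Introduction}

For a knot $K$ in $S^3$, let $S^3_K(r)$ be the oriented 3-manifold given by Dehn surgery along the slope $r=p/q$, where $p,q$ are coprime and $p>0$. We write $\cong$ for orientation-preserving homeomorphism. Surgeries along distinct slopes $r,r'$ are \emph{chirally cosmetic} if $S^3_K(r)\cong -S^3_K(r')$. For non-trivial knots there are two classical sources of examples.
\begin{itemize}
\item[(A)] $K$ is amphicheiral and $r'=-r$.
\item[(B)] $K$ is the $(2,k)$ torus knot $T_{2,k}$ and $\{r,r'\}=\left\{\frac{2k^2j}{kj+1},\frac{2k^2j}{kj-1}\right\}$ for an odd integer $j$. These are all the chirally cosmetic surgeries on torus knots \cite{ro,iis1}.
\end{itemize}
The \emph{chirally cosmetic surgery conjecture} \cite{it-LMO,iis2} predicted that there are no others. It is known for genus one alternating knots \cite{iis1}, alternating odd pretzel knots \cite{va}, most cable knots \cite{it-cable}, special alternating knots with many twist regions \cite{it-special}, positive 2-bridge knots \cite{it-2b}, and hyperbolic knots up to 15 crossings \cite{fps}. In general it is false: Ren \cite{re} recently found chiral knots with chirally cosmetic surgeries along slopes $\pm 1/q$.

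Ren's examples enlarge (A), and leave open whether (B) is the only family of its kind. Ozsv\'ath and Szab\'o \cite{os-rational} showed that slopes of the same sign can occur only for L-space surgeries. Our main result settles this case.

\begin{theorem}\label{theorem:main}
If a non-trivial knot admits chirally cosmetic surgeries along slopes of the same sign, then it is a $(2,k)$ torus knot and the slopes are as in \textup{(B)}.
\end{theorem}

Varvarezos \cite{va} proved that a non-trivial L-space knot has no cosmetic surgeries along slopes of opposite signs. So Theorem \ref{theorem:main} proves the conjecture for all L-space knots. By treating opposite signs for the other knots as well, we obtain the following.

\begin{theorem}\label{theorem:slopes}
If $K$ is non-trivial and $S^3_K(r)\cong -S^3_K(r')$ with $r\neq r'$, then either $r'=-r$, or $K$ and $r,r'$ are as in \textup{(B)}.
\end{theorem}

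\begin{corollary}\label{cor:main}
Let $K$ be a non-trivial knot that is not a $(2,k)$ torus knot.
\begin{itemize}
\item[(i)] If $S^3_K(r)$ and $S^3_K(r')$ are homeomorphic as unoriented manifolds, then $|r|=|r'|$.
\item[(ii)] If the Heegaard Floer invariant $\tau(K)$ or the degree three finite type invariant $v_3(K)$ is non-zero, then $K$ has no chirally cosmetic surgeries. In particular, this holds if $K$ is positive.
\end{itemize}
\end{corollary}

We do not determine which chiral knots satisfy $S^3_K(r)\cong -S^3_K(-r)$.

The method of \cite{it-special,it-2b} is to compare the determinant, signatures and finite type invariants, so it needs control of a diagram. We instead study the two surgery cores as a link in one 3-manifold. Their linking number is recorded by an integer $b$. The mixed difference of the correction terms along the two cores is a function supported in a short interval, and it can be computed from either surgery.

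For slopes of the same sign, this comparison and Donaldson's theorem force $b=2$ and $\Delta_K=\Delta_{T_{2,k}}$. To our knowledge it is open whether an L-space knot with this Alexander polynomial is a torus knot. We avoid this question by means of a quasimorphism coming from a pseudo-Anosov flow. For opposite signs, we use a descent that trades the given homeomorphism for one with smaller $p$. No computer calculation is used.

Section \ref{section:constraint} contains the correction term constraint. We prove Theorem \ref{theorem:main} in Section \ref{section:same}, and Theorem \ref{theorem:slopes} and Corollary \ref{cor:main} in Section \ref{section:opposite}.

\section{Correction term constraint}\label{section:constraint}

Floer homology is taken over $\Z/2$. Let $J$ be a knot and $p,q>0$. Let $\kappa\in H_1(S^3_J(p/q))$ be the class of the surgery core, so that the meridian of $J$ represents $\pm q\kappa$. The Spin$^c$ structures are labelled by $i\in\Z/p$ so that adding $\kappa$ is $i\mapsto i+1$ and conjugation is $i\mapsto q-1-i$ (see \cite{os-rational} and \cite[Section 4]{wu}). By \cite[Proposition 1.6]{nw}, the correction terms are
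\begin{equation}\label{eqn:NW}
d(S^3_J(p/q),i)=d(p,q,i)-2V_{\lfloor \min(i,\,p+q-1-i)/q\rfloor}\qquad(0\le i<p).
\end{equation}
Here the integers $V_s=V_s(J)\geq 0$ satisfy $V_s-V_{s+1}\in\{0,1\}$, and $d(p,q,i)$ is the correction term for the unknot. The recursion in \cite[Proposition 4.8]{os-d} gives
\begin{equation}\label{eqn:lens}
d(p,q,i+q)-d(p,q,i)=\frac{2i+1-p}{p}\qquad(0\le i<p).
\end{equation}

Call a positive $\gamma\in\Z+\frac12$ a \emph{gap} if $q\gamma<p/2$ and $V_{\gamma-1/2}>V_{\gamma+1/2}$. Let $S\subset\Z+\frac12$ consist of the positive non-gaps and the negatives of the gaps. Let $\ell$ be twice the largest gap, with $\ell=-1$ if there is none. Thus $\ell$ is odd and
\[ \ell<\Lambda:=p/q. \]
For an integer $b\ge1$ put $\HH=\Z+\frac{b+1}{2}$ and $L=b+\ell$. For $x\in\HH$ put
\[ F(x)=1_S(x+\tfrac b2)-1_S(x-\tfrac b2),\qquad \widehat F(x)=\sum_{j\in\Z}F(x+jp). \]
The following properties are immediate.
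\begin{itemize}
\item[(F1)] $F$ is even, $F(\pm L/2)=1$, and $F(x)=0$ for $|x|>L/2$.
\item[(F2)] The sum of $F$ over each residue class modulo $b$ is $1$.
\item[(F3)] If $b>\ell$, then $F$ takes only the values $0$ and $1$, and $F=1$ on the $c:=b-\ell-1$ points with $|x|<(b-\ell)/2$. We call these points \emph{central}.
\end{itemize}
For a second surgery $S^3_{J'}(p/q')$ we use the same letters with primes.

\begin{proposition}\label{prop:constraint}
Let $\varepsilon=\pm1$. Assume that $Y=S^3_J(p/q)\cong\varepsilon S^3_{J'}(p/q')$ with $q,q'>0$, and that $\kappa'=\pm bq\kappa$ in $H_1(Y)$. Then $b^2qq'\equiv\varepsilon\pmod p$, and
\[ \widehat F(x)=\widehat F'(bqx-pm)\qquad\text{for all }x,m\in\HH. \]
The same holds with the two surgeries exchanged.
\end{proposition}

\begin{proof}
Up to a common sign, the self-linking numbers of $\kappa$ and $\kappa'$ are $\bar q/p$ and $\varepsilon\bar q'/p$, where bars denote inverses modulo $p$. This gives the congruence. Conjugating the second labelling reverses $\kappa'$ and preserves \eqref{eqn:NW}, so we may assume $\kappa'=bq\kappa$. Then $\kappa=\varepsilon bq'\kappa'$, so the hypothesis is symmetric.

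For $\gamma\in\Z+\frac12$ let $f(\gamma)=\frac12\bigl(d(Y,i)-d(Y,i-1)\bigr)$, where $i=q(\gamma+\frac12)$. This function has period $p$ and mean zero. If $J$ is trivial, \eqref{eqn:lens} says that $f(\gamma+1)-f(\gamma)$ is $\frac1p-1$ for $\gamma\equiv-\frac12\pmod p$, and $\frac1p$ otherwise. The last term of \eqref{eqn:NW} adds $1$ to $f$ at each gap and subtracts $1$ at its negative. Hence $f(\gamma)=\frac\gamma p+\frac12-1_S(\gamma)$ for $|\gamma|\le p/2$, and
\[ f(x+\tfrac b2)-f(x-\tfrac b2)=\tfrac bp-\widehat F(x). \]

For a Spin$^c$ structure $\sfr$, define $x,y\in\HH/p\Z$ by writing its two labels as $q(x+\frac{b+1}2)$ and $q'(\varepsilon y+\frac{\varepsilon b+1}2)$. Then
\[ \tfrac12\bigl(d(Y,\sfr)-d(Y,\sfr-\kappa)-d(Y,\sfr-\kappa')+d(Y,\sfr-\kappa-\kappa')\bigr) \]
equals both $\frac bp-\widehat F(x)$ and $\frac bp-\widehat F'(y)$.

Adding $q\kappa$ to $\sfr$ adds $1$ to $x$ and $bq$ to $y$, so $y\equiv bqx+t$ for a constant $t$. The involution $\sfr\mapsto\bar\sfr+\kappa+\kappa'$ negates $x$ and $y$, so $2t\equiv0\pmod p$. If $b$ is even, then $t\in\Z+\frac12$, so $t\equiv p/2$. If $b$ is odd, then $t\in\Z$, and $t\not\equiv p/2$ because $\widehat F(0)$ is odd while $\widehat F'(p/2)$ would be even. In both cases $t\in p\HH$.
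\end{proof}

\section{Slopes of the same sign}\label{section:same}

In this section we prove Theorem \ref{theorem:main}. After mirroring, assume that
\[ S^3_K(p/q)\cong-S^3_K(p/q'),\qquad q>q'>0, \]
and let $g$ be the genus of $K$. By \cite[Theorem 1.6]{os-rational}, these manifolds are L-spaces. Hence $K$ is fibered \cite{gh,ni}. Moreover $\tau(K)=g$, $p/q\ge2g-1$, and the $V_s$ are the torsion coefficients of $\Delta_K$, with $V_{g-1}=1$ and $V_g=0$ \cite{os-lens,os-rational}. The L-space knots of genus one and two are $T_{2,3}$ and $T_{2,5}$ \cite{gh,frw}, so we assume $g\ge3$.

Since $q\ge2$, we have $p/q>2g-1$. So the two surgeries have the same set $S$, and $\ell=2g-1\ge5$. Choose $b$ with $\kappa'=\pm bq\kappa$ and $1\le b<p/2$. Then $F'=F$ and $L<p$. The proof has two steps.
\begin{description}
\item[Step A] We show that $b=2$, and that $\Delta_K$ and the slopes are as in (B).
\item[Step B] We show that $K$ is not hyperbolic.
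\end{description}

\subsection{Genus bound}

We first improve the inequality $\Lambda>\ell$ by using a definite 4-manifold, in the spirit of Greene \cite{gr}.

\begin{lemma}\label{lemma:genus}
Put $\eta=\Lambda-\ell$. Then $\eta>4$, and $\eta>5$ if $\ell\ge7$.
\end{lemma}

\begin{proof}
Write $p/q=a_1-1/(a_2-\cdots)$ with $a_1=\lceil p/q\rceil$ and $a_i\ge2$. Attach 2-handles to $B^4$ along $K$ and a chain of meridians with these framings. This gives a positive definite $W$ bounded by $S^3_K(p/q)$. Define $W'$ in the same way from $p/q'$.

The closed manifold $X=W\cup W'$ is simply connected and positive definite, so $H_2(X)$ has an orthonormal basis \cite{do}. Let $v=(v_i)$ be the class of the handle attached along $K$, and let $|v|=\sum|v_i|$. The class $v$ is primitive because $H_2(X,W)\cong H^2(W')$ is torsion-free.

The knot $K$ bounds a disk in the class $v$ in the negative definite manifold $-(X\setminus B^4)$. In this situation \cite[Theorem 1.1]{os-tau} gives $2\tau(K)+|v|\le a_1$. Hence $\eta>|v|$ and $2g\le\sum|v_i|(|v_i|-1)$. For a primitive vector, this sum is at most $2$ if $|v|\le3$, and at most $6$ if $|v|=4$.
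\end{proof}

\subsection{Alexander polynomial and slopes}

\begin{proposition}\label{prop:stepA}
Put $k=2g+1$. Then $b=2$ and $\Delta_K=\Delta_{T_{2,k}}$. Moreover $p=k^2j$, $q=\frac{kj+1}2$ and $q'=\frac{kj-1}2$ for an odd $j\ge1$.
\end{proposition}

\begin{proof}
Let $E$ be the support of $F$. By Proposition \ref{prop:constraint}, for each $x\in E$ there are unique $m,m'\in\HH$ such that
\[ y=bqx-pm\in E,\qquad y'=bq'x-pm'\in E. \]
The maps $x\mapsto y$ and $x\mapsto y'$ are permutations of $E$ that preserve $F$. Put $n=qm'-q'm$. Then
\begin{equation}\label{eqn:n}
q'y-qy'=pn,\qquad |n|<L/\Lambda,\qquad n\in\tfrac12\Z.
\end{equation}
The residues of $m$ and $y$ modulo $b$ determine each other. So (F2) gives
\begin{equation}\label{eqn:sum}
\sum_{x\,:\,m\equiv r\ (\mathrm{mod}\ b)}F(x)=1\quad(r\in\HH),\qquad\text{and}\qquad |m|\le\frac{(bq+1)L}{2p}.
\end{equation}
The same holds for $m'$, with $q'$ in place of $q$. In particular $m'$ takes every residue modulo $b$, so
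\begin{equation}\label{eqn:range}
b-1\le(bq'+1)L/p.
\end{equation}

\noindent
{\bf Case 1. $L<\Lambda$.}

All the numbers $n$ lie in one coset of $\Z$, so either they are all $0$ or they are all $\pm\frac12$. The former contradicts \eqref{eqn:n} at $y'=L/2$. Since $|q'y|,|qy'|<p/2$, we get $q'|y|+q|y'|=p/2$ for all $x\in E$. Now $|y|$ and $|y'|$ range over the same set and $q\ne q'$, so this set has diameter zero.

Hence $E=\{\pm L/2\}$. So $b=2$ by (F2), $L=k$, and $p=(q+q')k$. The gaps are $g-\frac12,g-\frac52,\ldots$, which means that $\Delta_K=\Delta_{T_{2,k}}$.

At $x=k/2$ we have $2m(q+q')=2q\pm1$ with $2m$ odd. This forces $2m=1$ and $q'=q-1$. Finally $p$ divides $b^2qq'+1=(q+q')^2$, so $k$ divides $q+q'$. This is the assertion. It remains to exclude the other cases.\\

\noindent
{\bf Case 2. $L\ge\Lambda$ and $b\le\ell+3$.}

Here $\eta\le b<\Lambda$ and $L<2\Lambda\le p$. Therefore
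\begin{equation}\label{eqn:eta}
b(2-L/\Lambda)=b(\Lambda+\eta-b)/\Lambda\ge\eta>4.
\end{equation}
If $q\ge2q'$, then $(bq'+1)L/p<bL/(2\Lambda)+1<b-1$, contradicting \eqref{eqn:range}. So $q<2q'$, and in particular $q'\ge2$ and $q\ge3$. Put
\[ \varphi=2b-(bq+1)L/p\ \ge\ 2b-(b+\tfrac13)(b+\ell)/\Lambda. \]
By \eqref{eqn:eta}, $\varphi>3$. We claim that some $M\in\HH$ satisfies
\[ L/\Lambda\le M\le\tfrac52,\qquad 2M<\varphi. \]
If $\eta>5$, then $6\le b\le\ell+3$. The function $2b-(b+\frac13)\frac{b+\ell}{\ell+5}$ is concave in $b$ and exceeds $5$ at both ends of this range. So we take $M=2$ or $\frac52$. Otherwise $\ell=5$, $\Lambda>9$ and $5\le b\le8$. For $b=5,7$ we have $\varphi>4$ and take $M=2$. For $b=6,8$ we have $L/\Lambda<\frac{13}9$ and take $M=\frac32$.

Since $b-M>(bq+1)L/(2p)$, \eqref{eqn:sum} shows that for $|r|\le M$ the sum of $F$ over $\{x:m=r\}$ is $1$. The same is true for $\{x:m'=r\}$. So the sums of $F$ over
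\[ \{x:0<m\le M\}\qquad\text{and}\qquad\{x:0<m'\le M-1\} \]
differ by one. We get a contradiction by showing that these two sets are equal.

By \eqref{eqn:n}, $|n|<\min(2,M)$. If exactly one of $m,m'$ were positive, we would have $|n|\ge q'\ge2$. If $m\le M$, then $qm'<q'M+M\le qM$, so $m'\le M-1$. Conversely, if $m'\le M-1$, then
\[ q'm<q(M-1)+M\le2q'(M-1)+1. \]
So $m<2M-\frac32\le M+1$, that is, $m\le M$.\\

\noindent
{\bf Case 3. $b\ge\ell+4$ and $L<p/2$.}

Let $y$ run through the $c\ge3$ central points in order. The successive differences of $y'$ are congruent modulo $p$ and less than $p/2$ in absolute value. So they all equal one integer $r$, and $qr\equiv q'\pmod p$. Since $qr\ne q'$, we have $|r|\ge(p-q')/q>\ell+3$. Then $(c-1)(\ell+4)\le L=2\ell+1+c$, which is false for $c\ge3$.\\

\noindent
{\bf Case 4. $b\ge\ell+4$ and $L\ge p/2$.}

Both $b$ and $p-L$ are at least $p/2-\ell$, so
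\begin{equation}\label{eqn:hole}
\min(b,\,p-L)>p/2-p/q+4.
\end{equation}
Write $q/q'=A/B$ in lowest terms, so that $By-Ay'=p(Am'-Bm)$.

First assume $A\ge3$ and $q\ge4$. Then $c\ge p/2-2\ell-1\ge2q-1$, so there are $A$ consecutive central points $y$ with $|y|\le A/2$. The corresponding numbers $Am'-Bm$ differ by integers and are distinct modulo $A$. So one of them has absolute value at least $(A-1)/2$, which gives $p-L\le p/A+B$. By \eqref{eqn:hole},
\[ B>4+p\left(\tfrac12-\tfrac1q-\tfrac1A\right). \]
If $A=3$, then $q\ge6$ and $B>4$. If $A\ge4$, then $p>9A$ gives $B>\frac92A-14\ge A$. Both contradict $B<A$.

Next assume $(A,B)=(2,1)$ or $(3,2)$, so that $p$ is odd. For $(2,1)$, take $y=1$ if $b$ is odd and $y'=\frac12$ if $b$ is even. For $(3,2)$, take $y'=1$ if $b$ is odd and $y=\frac32$ if $b$ is even. These points are central. The other one of $y,y'$ is congruent modulo $p$ to $\frac p2+\frac12$, $\frac p2+1$, $\frac p2+\frac32$, $\frac p2+1$, respectively. So $p-L\le3$, contradicting \eqref{eqn:hole}.

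Only $(q,q')=(3,1)$ is left. Then \eqref{eqn:range} reads $(b+1)(p-L)\le2p$, whereas \eqref{eqn:hole} gives $b(p-L)>(p/6+4)^2>2p$.
\end{proof}

\subsection{Excluding hyperbolic knots}

Each surgery core is a knot of small rational genus, in the sense of \cite{cg}. Step B is an inequality of Milnor--Wood type between such a knot and a singular orbit with many prongs. The rescaling of angles between prongs is inspired by the recalibration of Boyer, Gordon and Hu \cite{bgh}.

\begin{proposition}\label{prop:stepB}
$K$ is not hyperbolic.
\end{proposition}

\begin{proof}
Assume that $K$ is hyperbolic, so that its monodromy is pseudo-Anosov. Let $N\mu+N'\lambda$ be the degeneracy locus, where $N\ge1$ is the number of boundary prongs. The Euler--Poincar\'e formula gives $N\le4g-2=2k-4$. An L-space knot supports the tight contact structure \cite{he}, so its fractional Dehn twist coefficient is non-zero \cite{hkm}. That is, $N'\neq0$.

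By Proposition \ref{prop:stepA}, the distances from the degeneracy slope to $p/q'$ and to $p/q$ are therefore at least
\[ p-Nq'\ge4q'+k\ge3k-2\qquad\text{and}\qquad p-Nq\ge4q-k\ge k+2. \]
Hence the suspension flow extends to a pseudo-Anosov flow on each surgery \cite{fr}. The core is a singular orbit, and going once along it rotates its prongs non-trivially.

Let $Y=S^3_K(p/q')$, and let $P\ge3k-2$ be the number of prongs of its core. Write $[\alpha]\in\Z/p$ for the homology class of $\alpha\in\pi_1(Y)$, with $[\mu]=1$. Let $\gamma\in\pi_1(Y)$ be represented by the core of the \emph{other} surgery. Then $[\gamma]=\pm b=\pm2$. Moreover $\gamma^p$ is a longitude, hence a product of $g$ commutators.

The orbit space $\mathcal O$ of the flow lifted to $\widetilde Y$ is a plane with a singular stable foliation \cite[Section 4]{fm}. The group $\pi_1(Y)$ preserves this foliation and the orientation. Let $\mathcal V\subset\mathcal O$ be the set of lifts of the core. Distinct points of $\mathcal V$ lie on disjoint leaves. The leaf through $v\in\mathcal V$ cuts $\mathcal O$ into $P$ cyclically ordered open \emph{sectors}. For distinct $v,w\in\mathcal V$ we have:
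\begin{itemize}
\item[$(*)$] Each sector of $v$ that does not contain $w$ lies in the sector of $w$ that contains $v$.
\end{itemize}

Let $X$ be the set of families $a=(a_v)_{v\in\mathcal V}$, where $a_v$ is a sector of $v$ and $a_v\cap a_w\ne\emptyset$ for all $v,w$. By $(*)$, if $w\notin a_v$ then $v\in a_w$. So three elements of $X$ are pairwise distinct at no more than one $v$.

For $\theta\in\Z$ let $\chi(\theta)$ be the integer nearest to $2g\theta/P$, with ties going to the even integer. Then $\chi$ is odd and $\chi(\theta+P)=\chi(\theta)+2g$. Also $\chi(1)=0$, since $P>4g$. For $a,a',a''\in X$ put
\[ \Omega(a,a',a'')=\sum_{v\in\mathcal V}\bigl(\chi(\theta_v+\theta'_v)-\chi(\theta_v)-\chi(\theta'_v)\bigr), \]
where $\theta_v$ and $\theta'_v$ count, modulo $P$, the steps from $a_v$ to $a'_v$ and from $a'_v$ to $a''_v$. Each summand is a well-defined cocycle with values in $\{0,\pm1\}$, and vanishes unless the three sectors are distinct. So $\Omega$ is a $\pi_1(Y)$-invariant integral cocycle with $|\Omega|\le1$.

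\begin{claim}\label{claim:Phi}
For each $a\in X$ there is $\Phi\colon\pi_1(Y)\to\Q$ such that
\[ \Phi(\alpha)+\Phi(\beta)-\Phi(\alpha\beta)=\Omega(a,\alpha a,\alpha\beta a),\qquad\Phi(\alpha)\equiv2g[\alpha]/p\pmod{\Z}. \]
\end{claim}

\begin{proof}[Proof of Claim]
The integral group cocycles given by different $a$ are cohomologous. So we may assume that $a$ consists of the sectors containing a point $o\in\widetilde Y$ that lies on none of the leaves through $\mathcal V$.

Let $\xi$ be a closed 1-form on the complement of the core with period $1/p$ on $\mu$. Its period on the meridian $p\mu+q'\lambda$ of the core is $1$. Let $\omega$ be a path in $\widetilde Y$ that avoids the lifts of the core and has its endpoints off their leaves. Let $\theta_v(\omega)\in\Z$ be the signed number of times it crosses the prongs of $v$, where the meridian of $v$ counts $+P$.

Only finitely many $v$ have $|\theta_v(\omega)|\ge2$. Indeed, $\omega$ is homotopic, in the complement of the lifts, to a finite concatenation of arcs transverse to the stable foliation. Each such arc meets each leaf at most once. If two consecutive paths have $|\theta_v|\le1$ and their concatenation has $|\theta_v|=2$, then the three endpoints lie in distinct sectors of $v$. This happens for at most one $v$.

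So we can define
\[ \Phi(\omega)=2g\int_\omega\xi-\sum_v\chi(\theta_v(\omega)). \]
Adding a meridian of some $v$ to $\omega$ changes both terms by $2g$. Hence $\Phi(\omega)$ depends only on the endpoints. Let $\Phi(\alpha)$ be its value on a path from $o$ to $\alpha o$. Both properties follow from the definition.
\end{proof}

\begin{claim}\label{claim:axis}
There is $a\in X$ such that $\Omega(a,\gamma^ia,\gamma^{i+1}a)=0$ for all $i\ge1$.
\end{claim}

\begin{proof}[Proof of Claim]
We first show that $\gamma$ fixes no point of $\mathcal V$. Otherwise $\gamma=\zeta^i$ for a conjugate $\zeta$ of the core of $Y$. In the orbit space of the other flow, $\gamma$ generates the stabilizer of a lift $w$ of its core, and fixes no sector of $w$. So $\gamma$ fixes no other lift. As it fixes $\zeta w$, we get $\zeta w=w$, so $\zeta\in\langle\gamma\rangle$ and $i=\pm1$. Since $q'[\zeta]=\pm1$, this gives $2q'\equiv\pm1\pmod p$, which is false.

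Suppose that for some $v$, the points $\gamma v$ and $\gamma^{-1}v$ lie in different sectors $U^+$ and $U^-$ of $v$. By $(*)$, $\gamma^{\pm1}U^\pm\subset U^\pm$. So $v_i=\gamma^iv$ lies in $U^+$ for $i>0$ and in $U^-$ for $i<0$. Let $a_v=U^+$, and for $w\ne v$ let $a_w$ be the sector containing $v$. At each $v_j$, the families $\gamma^ia$ take only two values. At any other $w$, three distinct values would put some $v_i,v_{i'},v_{i''}$ with $i<i'<i''$ in distinct sectors of $w$. By $(*)$, the points $v_i$ and $v_{i''}$ would then lie in the same sector of $v_{i'}$, which is false. So $a$ has the required property.

Otherwise, for each $v$ let $a_v$ be the sector containing both $\gamma v$ and $\gamma^{-1}v$. This family is fixed by $\gamma$, so it suffices to show that it lies in $X$. Suppose $a_v\cap a_w=\emptyset$. Then $w\notin a_v$ and $v\notin a_w$. By $(*)$, $\gamma v$ and $\gamma w$ lie in different sectors of $v$. Hence $v$ and $w$ lie in different sectors of $\gamma^{-1}v$. By $(*)$ again, $w\in a_v$, a contradiction.
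\end{proof}

Take $a$ from Claim \ref{claim:axis} and $\Phi$ from Claim \ref{claim:Phi}. Then $\Phi(\gamma^p)=p\Phi(\gamma)\equiv\pm4g\pmod p$. Since $p\ge k^2>8g$, we get $|\Phi(\gamma^p)|\ge4g$. On the other hand, $\Phi(\alpha^{-1})=-\Phi(\alpha)$ and $|\Omega|\le1$. So $|\Phi|\le4g-1$ on any product of $g$ commutators. This is a contradiction.
\end{proof}

Baldwin and Sivek \cite[Proposition 6.8]{bs} showed that an L-space knot with the Alexander polynomial of $T_{2,k}$ is not a satellite. So by Propositions \ref{prop:stepA} and \ref{prop:stepB}, $K$ is a torus knot, and hence $K=T_{2,k}$. This proves Theorem \ref{theorem:main}.

\section{Slopes of opposite signs}\label{section:opposite}

In Theorem \ref{theorem:slopes}, the slope $0$ is excluded by homology and the slope $\infty$ by \cite{gl}. Let $\overline K$ be the mirror image of $K$. By Theorem \ref{theorem:main}, after exchanging $K$ and $\overline K$ if necessary, it remains to derive a contradiction from
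\begin{equation}\label{eqn:opposite}
S^3_K(p/q)\cong S^3_{\overline K}(p/q'),\qquad q>q'>0.
\end{equation}
We put $e=q-q'$ and $\rho=e/q'$. The integers $q,q'$ stay fixed, but $p$ will vary.

\subsection{Dedekind sum constraint}

Let $D(a,c)$ be twelve times the Dedekind sum. It is odd in $a$, and it is unchanged when $a$ is inverted modulo $c$. For coprime $a,c>0$ we have \cite{rg}
\[ D(a,c)+D(c,a)=\frac ac+\frac ca+\frac1{ac}-3,\qquad|D(a,c)|\le D(1,c)=c-3+\frac2c. \]
Put $\sigma(p)=D(q,p)-D(q',p)$ and $\omega(p)=D(p,q')-D(p,q)$. By reciprocity,
\begin{equation}\label{eqn:omega}
\omega(p)=\sigma(p)+h(p),\qquad h(p)=\frac e{qq'}\Bigl(p-\frac{qq'-1}p\Bigr).
\end{equation}
Note that $h$ is increasing.

For a non-trivial knot $K$ and any slope $p/q$, \cite[Proposition 9.6]{os-rational} (see also \cite{ha}) gives
\begin{equation}\label{eqn:hat}
\dim\widehat{HF}(S^3_K(p/q))=|p-q\nu|+|q|r_0.
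\end{equation}
Here $\nu=2\tau(K)-\epsilon(K)$ is odd or zero, $r_0>0$, $r_0\ge|\nu|$, and $r_0\equiv\nu\pmod2$. Equality $r_0=\nu$ holds exactly for L-space knots. The next lemma compares ranks with correction terms, following the method of \cite{nw}.

\begin{lemma}\label{lemma:rank}
Assume \eqref{eqn:opposite}. Then $\nu\geq1$, and there are integers $R\ge N>\nu$ with $eN=\min(p,q\nu)$ and $\sigma(p)=24eR/p>0$. With $t=\min(\Lambda,\nu)$ we have
\begin{equation}\label{eqn:lower}
\omega(p)>\rho\Lambda+23.5\,t/\Lambda>9.6\max(\rho,\sqrt\rho).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqn:hat}, $|p-q\nu|+qr_0=|p+q'\nu|+q'r_0$. This forces $\nu>0$. With $N=(r_0+\nu)/2$ it reads $eN=\min(p,q\nu)$. The knot $K$ is not an L-space knot, by the theorem of \cite{va} quoted in the introduction. So $N>\nu$.

Let $C=CFK^\infty(K)$ and $R=\sum_{s\in\Z}\dim H_*(C\{i<0,j\ge|s|\})$. The knot $\overline K$ has the same $R$. Indeed, its $s$-th complex is dual to $C\{i>0,j\le-|s|\}$. Exchanging $i$ and $j$ and applying $U^{1-|s|}$ identifies this with $C\{i<0,j\ge|s|\}$.

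Now combine \cite[Corollary 3.6]{nz}, \eqref{eqn:NW}, and the formula $\sum_id(p,q,i)=pD(q,p)/12$ \cite{ra}. For $Y=S^3_K(p/q)$ they give
\[ \dim HF_{\rm red}(Y)-\tfrac12\sum_id(Y,i)=qR-\tfrac p{24}D(q,p). \]
Comparing with the same formula for $\overline K$ gives $\sigma(p)=24eR/p$. Applying $\dim\widehat{HF}\le1+2\dim HF_{\rm red}$ to $S^3_K(1/n)$ with $n\to\infty$ gives $R\ge N$.

Since $N\ge2$, we have $24R-1\ge23.5N$. So \eqref{eqn:omega} gives the first inequality in \eqref{eqn:lower}. From $eN=qt$ and $N\ge t+1$ we get $t\ge\rho$. If $\Lambda\ge1$, then $t\ge\max(1,\rho)$, and the middle term of \eqref{eqn:lower} is at least $2\sqrt{23.5\rho t}$. If $\Lambda<1$, then $\rho<1$ and the middle term exceeds $23.5$.
\end{proof}

\subsection{Descent}

Call a pair $(p,b)$ with $p\ge1$ and $b\ge0$ \emph{realizable} if there are knots $J,J'$ and a homeomorphism $S^3_J(p/q)\cong S^3_{J'}(p/q')$ under which $\kappa'=\pm bq\kappa$. This depends only on $p$ and on $\pm b$ modulo $p$.

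\begin{lemma}\label{lemma:descent}
Let $(p,b)$ be realizable with $b\ge1$, and put $p^*=(b^2qq'-1)/p$. Then $(p^*,b)$ is realizable, $\omega(p^*)=-\omega(p)$, and $\sigma(p)+\sigma(p^*)\le0$.
\end{lemma}

\begin{proof}
Make the second core $C$ disjoint from the first, and regard it as a knot in $S^3\setminus J$. Pushing $C$ across the first core changes $\operatorname{lk}(J,C)$ by $\pm p$, so we may assume $\operatorname{lk}(J,C)=\pm b$.

The meridian of $J'$ is a slope $r/q'$ on $C$. Surgery on $J\cup C$ along $(p/q,r/q')$ gives $S^3$, so $pr-b^2qq'=\pm1$. The slopes $0,p/q',\infty$ of $J'$ are the slopes $b^2q/p,\infty,r/q'$ of $C$. Their cyclic order is preserved, so $r/q'<b^2q/p$ and $r=p^*$.

The knot $J\subset S^3_C(p^*/q')$ has a surgery to $S^3$. Let $C'\subset S^3$ be its core. The slopes $b^2q'/p^*,\infty,p/q$ of $J$ are the slopes $0,\pm p^*/q,\infty$ of $C'$. The sign is $+$ because $p/q<b^2q'/p^*$. Thus $S^3_{C'}(p^*/q)\cong S^3_C(p^*/q')$. The first core is now $J$, whose class is $\pm bq'$ times that of the second. Since $b^2qq'\equiv1\pmod{p^*}$, the pair $(p^*,b)$ is realizable.

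The remaining assertions follow from $pp^*\equiv-1\pmod{qq'}$, from $pp^*\ge qq'-1$, and from \eqref{eqn:omega}.
\end{proof}

\begin{lemma}\label{lemma:six}
If \eqref{eqn:opposite} holds, then $q'\ge6$.
\end{lemma}

\begin{proof}
We have $\omega(p)\le e+2q'-6+\frac2q+\frac2{q'}$. For $q'\le4$ this is at most $e+2.9$, which contradicts \eqref{eqn:lower}.

Let $q'=5$. The same comparison gives $e\le4$ and $t=\nu=1$. Then $e$ divides $q=e+5$, so $q=6$. Now \eqref{eqn:lower} forces $p\equiv11\pmod{30}$ and $\omega(p)=\frac{86}{15}$. Writing $p=30j+11$, we find $R=\frac54(2+5j-j^2)$. So $p=71$ or $101$.

Solving $30b^2\equiv1\pmod p$ shows that $(71,20)$ or $(101,8)$ is realizable. In the latter case $(19,8)$ is realizable by Lemma \ref{lemma:descent}. For $(71,20)$ we have $\ell,\ell'\le13$, so $\widehat F(\frac12)=1$ and $\widehat F'(\frac{49}2)=0$. For $(19,8)$ we have $\ell,\ell'\le3$, so $\widehat F'(\frac12)=1$ and $\widehat F(-\frac{17}2)=0$. Both contradict Proposition \ref{prop:constraint}.
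\end{proof}

Call a realizable pair \emph{reduced} if $2\le b<p/2$ and $p^*\ge p$.

Start from \eqref{eqn:opposite} with $0\le b\le p/2$. As long as $b\ge2$ and $p^*<p$, replace $p$ by $p^*$, and replace $b$ by its least absolute residue modulo $p^*$. This gives a sequence $p=p_n>\cdots>p_0$. It ends at a pair $(p_0,b_0)$ that is reduced or has $b_0\le1$. Since $\omega(p_{i+2})=\omega(p_i)$ and $h$ is increasing, we have $\sigma(p)\le\sigma(p_0)$ for even $n$, and $\sigma(p)\le\sigma(p_1)$ for odd $n$.

If $b_0\le1$, then $qq'\equiv1\pmod{p_0}$. So $\sigma(p_0)=0$, and $\sigma(p_1)\le0$ if $n\geq1$. This contradicts $\sigma(p)>0$. Hence $(p_0,b_0)$ is reduced. If $n\ge1$, then $p_1\ge p_0^*$ by the choice of $b_0$, so $\sigma(p_1)\le\sigma(p_0^*)$. Renaming, we have a reduced pair $(p,b)$ with
\begin{equation}\label{eqn:goal}
\max(\sigma(p),\sigma(p^*))>0,\qquad|\omega(p)|>9.6\max(\rho,\sqrt\rho),\qquad q>q'\ge6.
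\end{equation}
We show that no such pair exists.

\subsection{Reduced pairs}

For a reduced pair we have $b^2>\Lambda\Lambda'$, so $b>\Lambda>\ell$. Also $L,L'<2p/3$. Let $E$ be the set of pairs $(x,y)$ with $F(x)=F'(y)=1$ and $y\in bqx+p\HH$. By Proposition \ref{prop:constraint}, (F2) and (F3), the set $E=-E$ has $b$ points. Its projections are the supports of $F$ and $F'$, and both are complete residue systems modulo $b$.

\begin{lemma}\label{lemma:line}
$E$ lies on a line through the origin.
\end{lemma}

\begin{proof}
Assume not. Then $b\ge4$. We begin with two observations. They use only $q,q'\ge6$, so they also hold with the two sides exchanged.

\smallskip
(a) \emph{Let $u\equiv bq\pmod p$ with $|u|\le p/2$. If $b\ge\ell+2$, then $|u|\le L'$ and $L'+|u|\ge(4p-1)/q'>4\ell'$.}

Let $zq'\equiv1\pmod p$ with $|z|<p/2$. Then $q'|z|=jp\pm1$ with $j<q'/2$, so $p-|z|\ge(4p-1)/q'$. Order $E$ cyclically by $x$ modulo $b$. Since $L\le2b-2$, each difference of consecutive points has the form $(1+ib,\delta)$, where $i\in\{0,\pm1\}$, $\delta\equiv u+iz\pmod p$ and $|\delta|\le L'$. These differences sum to zero, so they cannot all lie on one affine line. But if $|u|>L'$, then $i\ne0$ and only two differences can occur. And if $L'+|u|<p-|z|$, then always $\delta=u+iz$. This proves (a).

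\smallskip
(b) \emph{It is impossible that $b=\ell+1$, $\Lambda<b$ and $\ell'\le b+1$.}

In this case $b$ is even, $u=bq-p$ satisfies $0<u<q$, and $y\equiv ux\pmod p$ on $E$. For $|x|\le b-\frac32$ we have $|ux|<p-L'/2$, so $y=ux$. Some such point has $|x|\ge(b-1)/2$, so $u\le3$. The remaining two points have $|ux-y|\le4b-1<p$. So $y=ux$ on all of $E$, a contradiction.\\

\noindent
{\bf Case 1. $b<\Lambda'$.}

If $b\ge\ell+2$, then $2L'\le4(p-1)/q'$ contradicts (a). If $b=\ell+1$, then $\Lambda'<b^2/(b-1)<b+2$ contradicts (b).

From now on $b>\max(\Lambda,\Lambda')$. This condition is symmetric, so we assume $\ell\le\ell'$ instead of $q>q'$.\\

\noindent
{\bf Case 2. $b\le\ell+3$.}

By (b), $\ell'\ne b-1$. So $\ell=\ell'\in\{b-2,b-3\}$, and we may again assume $q>q'$. Put $u=bq-p<(b-\ell)q$ and $u'=bq'-p$. Then $0<u'\le u-b$ and $uu'\equiv1\pmod p$.

If $b=4$, both projections of $E$ are $\{\pm\frac12,\pm\frac52\}$. As $E$ is not collinear, $u\equiv\pm5$ and $25\equiv\pm1\pmod p$. Since $p>8$ is odd, $p=13$. Then $q$ or $q'$ is congruent to $2$ modulo $13$, contradicting $6\le q,q'<p$.

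So $\ell\ge3$. We claim that $u\le L'$. If $b$ is even, then $u<3q<p$, and the point with $x=\frac12$ has $y=u/2$. If $b$ is odd, then $p-u\ge q(\ell-2)+2>L'$, and the claim follows from (a). Hence $u'\le\ell$. Now (a) with the sides exchanged gives $4\ell<L+u'\le3\ell+3$, a contradiction.\\

\noindent
{\bf Case 3. $c=b-\ell-1\ge3$.}

Define $u\in\Z$ by $(1,u)\in E$ if $b$ is odd, and by $(\frac12,\frac u2)\in E$ if $b$ is even. Then $y\equiv ux\pmod p$ on $E$. We first show that $|u|<p-L'$. This is clear for odd $b$.

Suppose it fails for even $b$. Change the sign of $y$ so that $p-L'\le u\le L'$. The odd integer $\delta=2u-p$ satisfies $|\delta|\le2L'-p<p-L'$. So the central points $x\in\frac12+2\Z$ have $y=p/4+\delta x/2$. This gives
\[ |\delta|(c-3)\le2L'-p. \]
Since $b\ge p/2-\ell'>2\ell'$, the point $y=\frac12$ is central for $F'$. The corresponding $x$ satisfies $2x\delta\equiv2\pmod p$ with $2x\delta$ odd. So $|\delta|L\ge p-2>L$, and $|\delta|\ge3$. With $b\ge\ell+5$, the displayed inequality yields $p\le2(\ell+\ell')+7$. As $p>2b\geq2\ell+10$, we get $\ell'\ge3$, so $p\ge19$. As $\ell+\ell'<(\frac16+\frac17)p$, we also get $p<19$, a contradiction.

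Thus $|u|<p-L'$. So $y=ux$ at all central points, and $|u|(c-1)\le L'$. If $\ell=-1$, all points are central. If $|u|\le2$, then $|ux-y|<p$ on $E$. In both cases $E$ would be collinear, so $\ell\ge1$ and $|u|\ge3$. We have
\begin{equation}\label{eqn:uc}
(|u|-1)(c-1)\le\ell+\ell'+2,
\end{equation}
so $|u|+c\le\frac12(\ell+\ell')+5$. By (a),
\[ 4\ell'+1\le L'+|u|\le\tfrac32(\ell+\ell')+6. \]
Hence $\ell=\ell'\in\{1,3,5\}$, and $p>7\ell$. Some point of $E$ has $|x|=(b\pm1)/2$, and there $|ux|>L'/2$. Therefore
\begin{equation}\label{eqn:wrap}
2p\le|u|(b+1)+L'.
\end{equation}

If $c\ge4$, then \eqref{eqn:uc} leaves $(\ell,|u|)=(3,3),(5,3),(5,4),(5,5)$, with $b$ at most $9,13,11,10$, respectively. Each violates \eqref{eqn:wrap}.

If $c=3$, then $|u|\le\ell+2$. Equality holds: use $|u|\ge3$ for $\ell=1$, \eqref{eqn:wrap} for $\ell=3$, and (a) for $\ell=5$. By symmetry, the inverse of $u$ modulo $p$ is also $\pm(\ell+2)$. So $p$ divides $(\ell+2)^2\pm1$. For $\ell=1,3,5$ we have $10<p\le12$, $21<p\le25$, $35<p\le42$, respectively. The only solution is $\ell=3$ and $p=24$. But then $\{q,q'\}=\{6,7\}$, and $6$ is not coprime to $p$.
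\end{proof}

\subsection{Evaluation of the Dedekind sums}

Let $(s,\varepsilon w)$, with $s,w>0$ and $\varepsilon=\pm1$, generate the intersection of the line of Lemma \ref{lemma:line} with the lattice $\{(x,y)\in\Z^2:y\equiv bqx\pmod p\}$. Then
\begin{equation}\label{eqn:swmn}
bqs=mp+\varepsilon w,\qquad bq'w=np+\varepsilon s
\end{equation}
for some integers $m,n$, and $sm\equiv wn\pmod b$. The vector is primitive in the lattice, and the projections of $E$ are complete residue systems. So each of the triples $(b,s,m)$ and $(b,w,n)$ is pairwise coprime. Moreover $(b-1)s\le L<2b$ and $(b-1)w\le L'$. It follows that $s\le3$ and $m,n\ge1$. Call a triple \emph{exceptional} if it is a permutation of $(2,3,5)$.

Suppose $w\ge2$. Then $p>q'(bw-b-w)$, and \eqref{eqn:swmn} with $s<q'$ gives $n(bw-b-w)\le bw$. That is, $\frac1b+\frac1w+\frac1n\ge1$. So $n=1$ or $(b,w,n)$ is exceptional.

Suppose $s\ge2$. Then $\Lambda>\max(b-2,1)$, and $(b-1)w<b+b^2/\Lambda$ gives $w\le5<q$. So the same argument applies to $(b,s,m)$. Since $bq>p$, we have $m\ne1$, so $(b,s,m)$ is exceptional.

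Equations \eqref{eqn:swmn} imply
\begin{equation}\label{eqn:dual}
bqn=wp^*-\varepsilon m,\qquad bq'm=sp^*-\varepsilon n.
\end{equation}
So $p^*$ satisfies \eqref{eqn:swmn} with $(s,w,m,n,\varepsilon)$ replaced by $(n,m,w,s,-\varepsilon)$.

\begin{lemma}\label{lemma:formula}
Let $\chi=1$ if $(b,s,m)$ is exceptional and $\chi=0$ otherwise. Define $\chi'$ similarly from $(b,w,n)$. Then
\[ \sigma(p)=\frac{b^2-1}p\bigl(q(s^2-1)-q'(w^2-1)\bigr)-24(\chi-\chi'). \]
The corresponding formula holds for $p^*$.
\end{lemma}

\begin{proof}
We use the three-term relation of Rademacher and Dieter \cite[Lemma 1]{gi}. It says that if $w=ac-mp>0$ and $ci-mj=1$, then
\[ D(a,p)=D(m,c)+D(aj-pi,w)+\frac{p^2+c^2+w^2}{pcw}-3. \]
Apply it with $(a,m,c)$ replaced by $(\varepsilon q,\varepsilon m,bs)$. By \eqref{eqn:swmn} and \eqref{eqn:dual}, $bn(aj-pi)\equiv\varepsilon\pmod w$. Hence
\[ D(q,p)=D(m,bs)+D(bn,w)+\varepsilon\Bigl(\frac{p^2+b^2s^2+w^2}{pbsw}-3\Bigr), \]
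and symmetrically for $D(q',p)$. Put $\Psi(s,m)=D(m,bs)-D(bm,s)-D(sm,b)$. Since $sm\equiv wn\pmod b$,
\[ \sigma(p)=\Psi(s,m)-\Psi(w,n)+\frac{\varepsilon(b^2-1)(s^2-w^2)}{pbsw}. \]
We have $\Psi(s,m)=\frac m{bs}(b^2-1)(s^2-1)-24\chi$. This is trivial for $s=1$, and it is reciprocity for $m=1$. In the exceptional cases both sides equal $-4,-\frac{12}5,\frac85$ for $m=5,3,2$. Substituting $\frac m{bs}=\frac qp-\frac{\varepsilon w}{pbs}$ and its analogue for $n$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:slopes}]
We contradict \eqref{eqn:goal}. Put $\theta=1-1/(qq')\ge\frac{41}{42}$. By \eqref{eqn:omega} and Lemma \ref{lemma:formula}, $\omega(p)=G'-G$, where
\[ G=\Lambda+\frac{\theta-(b^2-1)(s^2-1)}\Lambda+24\chi \]
and $G'$ is defined in the same way from $\Lambda',w,\chi'$.\\

\noindent
{\bf Case 1. Neither triple is exceptional.}

Then $s=1$, so $\sigma(p)\le0$. If $w=1$, then $\sigma(p)=0$, and $\sigma(p^*)\le0$ by Lemma \ref{lemma:descent}. Otherwise $n=1$, and $\sigma(p^*)\le0$ by Lemma \ref{lemma:formula}.\\

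\noindent
{\bf Case 2. Exactly one triple is exceptional.}

Passing to $p^*$ and exchanging the two sides do not change $|\omega(p)|$. So we may assume that $s=1$ and that $(b,w,n)$ is exceptional, where $1+\rho$ is now the larger of $q/q'$ and $q'/q$.

By \eqref{eqn:swmn}, $|\Lambda'-30/n^2|\le1/(6n)$. For each of $n=2,3,5$, this gives $5<G'<6.6$. Also $G=\Lambda+\theta/\Lambda>1.9$, with $\Lambda<6$ and $1/\Lambda<\Lambda'/\Lambda\le1+\rho$. Hence $|\omega(p)|<\max(4.7,\rho)$, and it suffices to show $\rho\ge\frac14$.

We have $m\equiv wn\equiv1\pmod b$. If $m=1$, then $|nq-wq'|=(nw-1)/b$. For $\{n,w\}=\{3,5\},\{2,5\},\{2,3\}$, this and $q,q'\ge6$ give $1+\rho\ge\frac{23}{18},\frac94,\frac{17}{12}$, respectively. If $m\ge b+1$, then $\Lambda\le(b+w/6)/(b+1)$. So $\Lambda\le\frac56$ and $\Lambda'\ge\frac76$ for $n=5$, while $\Lambda<1$ and $\Lambda'>3$ for $n=2,3$. In all cases $\rho>\frac14$.\\

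\noindent
{\bf Case 3. Both triples are exceptional.}

If $(s,m)=(w,n)$, then \eqref{eqn:swmn} gives $q=q'$. So $(s,m)=(n,w)$, and \eqref{eqn:swmn} gives $q/q'=m^2/n^2$. Thus $\rho\ge\frac54$. Since $m^2$ divides $q$ and $n^2$ divides $q'$, both $m^2\Lambda$ and $n^2\Lambda'$ lie in $[29,31]$. This gives $4<G,G'<8$, so $|\omega(p)|<4$.

Each case contradicts \eqref{eqn:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For an orientation-reversing homeomorphism, (i) is Theorem \ref{theorem:slopes}. For an orientation-preserving one, it is \cite[Theorem 1.2]{nw}.

For (ii), Theorem \ref{theorem:slopes} leaves only $S^3_K(r)\cong-S^3_K(-r)$ with $r\neq0,\infty$. Then \eqref{eqn:hat} gives $\nu=0$, so $\tau(K)=0$. Also $v_3(K)=0$ by \cite[Corollary 1.3]{it-LMO}. Finally, a non-trivial positive knot has $\tau(K)=g(K)>0$ \cite{li}.
\end{proof}

\begin{thebibliography}{HKM}

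\bibitem[BS]{bs} J.\ Baldwin and S.\ Sivek, {\em L-spaces and knot traces.} arXiv:2501.00914.

\bibitem[BGH]{bgh} S.\ Boyer, C.\ Gordon and Y.\ Hu, {\em Recalibrating $\mathbb{R}$-order trees and $\mathrm{Homeo}_+(S^1)$-representations of link groups.} J. Topol. 17 (2024).

\bibitem[CG]{cg} D.\ Calegari and C.\ Gordon, {\em Knots with small rational genus.} Comment. Math. Helv. 88 (2013).

\bibitem[Do]{do} S.\ Donaldson, {\em An application of gauge theory to four-dimensional topology.} J. Differential Geom. 18 (1983).

\bibitem[FRW]{frw} E.\ Farber, B.\ Reinoso and L.\ Wang, {\em Fixed-point-free pseudo-Anosov homeomorphisms, knots and the cinquefoil.} Geom. Topol. 28 (2024).

\bibitem[FM]{fm} S.\ Fenley and L.\ Mosher, {\em Quasigeodesic flows in hyperbolic 3-manifolds.} Topology 40 (2001).

\bibitem[Fr]{fr} D.\ Fried, {\em Transitive Anosov flows and pseudo-Anosov maps.} Topology 22 (1983).

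\bibitem[FPS]{fps} D.\ Futer, J.\ Purcell and S.\ Schleimer, {\em Excluding cosmetic surgeries on hyperbolic 3-manifolds.} J. Comput. Geom. 16 (2025).

\bibitem[Gh]{gh} P.\ Ghiggini, {\em Knot Floer homology detects genus-one fibred knots.} Amer. J. Math. 130 (2008).

\bibitem[Gi]{gi} K.\ Girstmair, {\em Dedekind sums with predictable signs.} Acta Arith. 83 (1998).

\bibitem[GL]{gl} C.\ Gordon and J.\ Luecke, {\em Knots are determined by their complements.} J. Amer. Math. Soc. 2 (1989).

\bibitem[Gr]{gr} J.\ Greene, {\em L-space surgeries, genus bounds, and the cabling conjecture.} J. Differential Geom. 100 (2015).

\bibitem[Ha]{ha} J.\ Hanselman, {\em Heegaard Floer homology and cosmetic surgeries in $S^3$.} J. Eur. Math. Soc. 25 (2023).

\bibitem[He]{he} M.\ Hedden, {\em Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant.} J. Knot Theory Ramifications 19 (2010).

\bibitem[HKM]{hkm} K.\ Honda, W.\ Kazez and G.\ Mati\'c, {\em Right-veering diffeomorphisms of compact surfaces with boundary.} Invent. Math. 169 (2007).

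\bibitem[IIS1]{iis1} K.\ Ichihara, T.\ Ito and T.\ Saito, {\em Chirally cosmetic surgeries and Casson invariants.} Tokyo J. Math. 44 (2021).

\bibitem[IIS2]{iis2} K.\ Ichihara, T.\ Ito and T.\ Saito, {\em On constraints for knots to admit chirally cosmetic surgeries and their calculations.} Pacific J. Math. 321 (2022).

\bibitem[It1]{it-LMO} T.\ Ito, {\em On LMO invariant constraints for cosmetic surgery and other surgery problems for knots in $S^3$.} Comm. Anal. Geom. 28 (2020).

\bibitem[It2]{it-cable} T.\ Ito, {\em A note on chirally cosmetic surgery on cable knots.} Canad. Math. Bull. 64 (2021).

\bibitem[It3]{it-special} T.\ Ito, {\em Special alternating knots with sufficiently many twist regions have no chirally cosmetic surgeries.} arXiv:2301.09855.

\bibitem[It4]{it-2b} T.\ Ito, {\em A non-torus positive 2-bridge knot does not admit chirally cosmetic surgeries.} arXiv:2311.02829.

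\bibitem[Li]{li} C.\ Livingston, {\em Computations of the Ozsv\'ath--Szab\'o knot concordance invariant.} Geom. Topol. 8 (2004).

\bibitem[Ni]{ni} Y.\ Ni, {\em Knot Floer homology detects fibred knots.} Invent. Math. 170 (2007).

\bibitem[NW]{nw} Y.\ Ni and Z.\ Wu, {\em Cosmetic surgeries on knots in $S^3$.} J. Reine Angew. Math. 706 (2015).

\bibitem[NZ]{nz} Y.\ Ni and X.\ Zhang, {\em Characterizing slopes for torus knots.} Algebr. Geom. Topol. 14 (2014).

\bibitem[OS1]{os-d} P.\ Ozsv\'ath and Z.\ Szab\'o, {\em Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary.} Adv. Math. 173 (2003).

\bibitem[OS2]{os-tau} P.\ Ozsv\'ath and Z.\ Szab\'o, {\em Knot Floer homology and the four-ball genus.} Geom. Topol. 7 (2003).

\bibitem[OS3]{os-lens} P.\ Ozsv\'ath and Z.\ Szab\'o, {\em On knot Floer homology and lens space surgeries.} Topology 44 (2005).

\bibitem[OS4]{os-rational} P.\ Ozsv\'ath and Z.\ Szab\'o, {\em Knot Floer homology and rational surgeries.} Algebr. Geom. Topol. 11 (2011).

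\bibitem[RG]{rg} H.\ Rademacher and E.\ Grosswald, Dedekind sums. Carus Math. Monographs 16, 1972.

\bibitem[Ra]{ra} J.\ Rasmussen, {\em Lens space surgeries and a conjecture of Goda and Teragaito.} Geom. Topol. 8 (2004).

\bibitem[Re]{re} Q.\ Ren, {\em Families of cosmetic surgeries.} arXiv:2604.02672.

\bibitem[Ro]{ro} Y.\ Rong, {\em Some knots not determined by their complements.} In: Quantum topology, World Scientific, 1993.

\bibitem[Va]{va} K.\ Varvarezos, {\em Heegaard Floer homology and chirally cosmetic surgeries.} arXiv:2112.03144.

\bibitem[Wu]{wu} Z.\ Wu, {\em A cabling formula for $\nu^+$ invariant.} arXiv:1501.04749.

\end{thebibliography}
\end{document}
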